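\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=29mm]{geometry}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\sw}{sw}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}
\title[Monodromy groups in arbitrary characteristic]{Primitive monodromy groups of bounded genus in arbitrary characteristic}
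\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to Y$ be an indecomposable separable cover of curves in characteristic $p$, of degree large compared with the genus of $X$. Wild ramification is allowed. We show that, unless the socle of the monodromy group itself has characteristic $p$, either the Galois closure has genus at most one, or the socle is $\Alt(m)^t$ acting on $t$-tuples of $k$-subsets with $kt\le3$. A socle of Lie type in characteristic $p$ can act only in degree polynomial in the minimal degree of a simple factor. This carries the group-theoretic part of the Neftin--Zieve classification over to every characteristic. The case $k=3$, which is impossible over $\mathbb C$, occurs for rational functions in every odd characteristic.
\end{abstract}
\maketitle

\section{Introduction}

By the Riemann--Hurwitz formula, the genus of a cover of curves is determined by the numbers of orbits of its ramification groups. This is one reason for studying primitive groups that contain a permutation with few cycles. M\"uller~\cite{Mu} treated two cycles, and Guest, Morris, Praeger and Spiga~\cite{GMPS1,GMPS2} treated four. One intended application is to the monodromy groups of Siegel functions, which are rational functions with at most two poles. The underlying problem is to find the primitive groups that are monodromy groups of rational functions, or of covers of a given genus, with no assumption on any fibre.

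Over $\mathbb C$ this problem has been solved in large degree. The programme of Guralnick and Thompson~\cite{GT} on composition factors was completed by Frohardt and Magaard~\cite{FM}. After work of Guralnick and Shareshian~\cite{GS}, the groups themselves were determined by Neftin and Zieve~\cite{NZ1,NZ2}. In positive characteristic, inertia groups need not be cyclic and the Hurwitz bound fails, and Abhyankar~\cite{Ab1,Ab2} found many further examples. Guralnick~\cite{Gu} proposed an analogue of the Guralnick--Thompson conjecture and proved it for groups of Lie type of bounded dimension; see also~\cite[Conjecture~4.12]{Bu}. We know of no earlier analogue of the Neftin--Zieve list for wildly ramified covers. The aim of this paper is to provide one.

The \emph{monodromy group} of a separable cover $X\to Y$ of degree $n$ is the Galois group of its Galois closure, acting on the $n$ sheets. It is primitive exactly when the cover is indecomposable.

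\begin{theorem}\label{main}
There are an absolute constant $\gamma$ and, for each $g\ge0$, a number $n_0(g)$ with the following property. Let $X\to Y$ be an indecomposable separable cover of smooth projective curves over an algebraically closed field of characteristic $p\ge0$. Suppose that $X$ has genus $g$ and that the degree $n$ is at least $n_0(g)$. Then the monodromy group $G$ satisfies one of the following:
\begin{enumerate}
\item $\Alt(m)^t\le G\le\Sym(m)\wr\Sym(t)$, acting on $t$-tuples of $k$-subsets of $\{1,\dots,m\}$, where $kt\le3$;
\item $G$ is affine, $n$ is a prime or the square of a prime, the order of a point stabilizer divides $24$, and the Galois closure has genus at most $1$;
\item $G$ is affine and $n$ is a power of $p$;
\item the socle of $G$ is a direct power of a simple group of Lie type of rank $r$ over $\F_q$, where $q$ is a power of $p$, and $n\le q^{\gamma r}$.
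\end{enumerate}
\end{theorem}

\begin{remark}
The number $n_0(g)$ does not depend on $p$. In (4), the degree is at most a fixed power of the minimal degree of the simple group, so the number of simple factors is bounded. Additive polynomials give examples of~(3), and the equations in~\cite{Ab2} give examples of~(4). We do not determine which groups in (3) and (4) occur, nor do we list ramification types.
\end{remark}

For the affine groups, which are the subject of~\cite{GMPS1}, the genus is almost linear in the degree.

\begin{theorem}\label{affine}
Let $X\to Y$ be an indecomposable separable cover with affine monodromy group, whose degree $n$ is not a power of $p$. If the Galois closure has genus at least $2$, then $X$ has genus at least $n^{1-o(1)}$ as $n\to\infty$, uniformly in $p$.
\end{theorem}

Over $\mathbb C$, part (1) of Theorem~\ref{main} holds with $kt\le2$, and all three such pairs $(k,t)$ occur~\cite{NZ1,NZ2}. Wild ramification makes the bound $3$ necessary.

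\begin{theorem}\label{example}
Let $q\ge7$ be a power of an odd prime $p$. Then $\Sym(q)$, acting on $3$-subsets, is the monodromy group of a rational function in characteristic $p$.
\end{theorem}

The cover used here belongs to the circle of trinomial covers studied in~\cite{Ab1}. The only pair in (1) whose occurrence we leave undecided is $(k,t)=(1,3)$.

Our starting point is the fixed point ratio method of~\cite{GT,Gu}. In characteristic zero, the genus of the Galois closure is at least $|G|/84$ once it exceeds $1$, so small fixed point ratios can be ignored. In characteristic $p$ they cannot. We therefore prove weaker substitutes for the Hurwitz bound, and measure every error term against the genus of an auxiliary representation. The comparison of permutation characters, and of ordered with unordered tuples, comes from~\cite{Gu,GS,NZ1}. The Grothendieck--Ogg--Shafarevich formula takes the role played by Scott's inequality in~\cite{FM}, and our use of tensor invariants is in the spirit of~\cite{GTi}. Theorems~\ref{main} and~\ref{affine} depend on the classification of finite simple groups.

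\section{Notation and preliminary observations}

\begin{notation}
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item Curves are smooth, projective and connected, over an algebraically closed field $\K$ of characteristic $p$. If $p=0$, a $p$-group is trivial. Logarithms are to base $2$. We write $a\ll b$ for $a=O(b)$, and $c$ for positive absolute constants which may change at each occurrence. Limits refer to sequences of covers, along which $p$ may vary.

\item Let a finite group $G$ act faithfully on a curve $Z$. Put $Y=Z/G$ and
\[\chi=\chi(Z,G)=(2g(Z)-2)/|G|.\]
Choose a point above each branch point, and let $I=I_0\ge I_1\ge\cdots$ be its ramification groups in the lower numbering. Then $I=P\rtimes C$, where $P=I_1$ is a $p$-group and $C$ is a cyclic $p'$-group. We call such a group \emph{$p$-by-cyclic}. Put $w=w(I)=\sum_{i\ge1}(|I_i|-1)$.

\item For a class function $u$ on $G$, put
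\[\mu(u)=\sum_{I}\sum_{i\ge0}\frac1{|I|}\sum_{1\ne x\in I_i}u(x),\qquad e(u)=\chi\,u(1)-\mu(u).\]
For a normal subset $B$, we write $\mu(B)$ for the value of $\mu$ on its indicator function. If $u\le u'$ and $u(1)=u'(1)$, then $e(u)\ge e(u')$.

\item The number of orbits of $H$ on $\Gamma$ is $\orb(H,\Gamma)$. The \emph{fixed point ratio} on $\Gamma$ is the permutation character divided by $|\Gamma|$.
\end{enumerate}
\end{notation}

The number $e(u)$ is the inner product of $u$ with the virtual character $H^1-H^0-H^2$ of $Z$. We use the following standard facts; see~\cite[Chapters IV and VI]{Se}.
\begin{itemize}
\item[(E1)] $e(1_H^G)=2g(Z/H)-2\ge-2$ for $H\le G$. In particular $\mu(G)\le\chi+2$.
\item[(E2)] $e(\psi)\ge0$ for every nontrivial irreducible character $\psi$.
\item[(E3)] The value of $e$ is unchanged by induction from a subgroup acting on $Z$, and by inflation from a quotient $G/K$ acting on $Z/K$.
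\item[(E4)] If $K\trianglelefteq H\le G$, then $\chi(Z,G)\ge\chi(Z/K,H/K)/|G:H|$.
\item[(E5)] For a complex representation $M$ of $I$, the Swan conductor
\[\sw(M)=\sum_{i\ge1}\frac{|I_i|}{|I|}\dim(M/M^{I_i})\]
is an integer.
\end{itemize}
Let $\Gamma$ be a transitive $G$-set. Applying (E1) and keeping only the terms $i=0,1$ at one branch point gives
\begin{equation}\label{orbits}
\orb(I,\Gamma)+\frac{\orb(P,\Gamma)}{|C|}\le2+|\Gamma|\Big(\chi+\frac2{|I|}\Big).
\end{equation}

A finite group acting faithfully on a curve of genus at most $1$ lies in $\PGL_2(\K)$, or has a normal subgroup of translations of rank at most $2$ and index dividing $24$. From the known lists of such groups, $\chi>0$ whenever $G$ contains a nonabelian simple group other than $\Alt(5)$ and $\PSL_2(p^a)$, a direct product of two nonabelian simple groups, or an elementary abelian group of order $\ell^4$ with $\ell\ne p$ prime.

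The next lemma follows Stichtenoth's analysis of curves with many automorphisms~\cite{St}.

\begin{lemma}\label{small}
Suppose that $0<\chi<1/42$. Then there is an inertia group $I$ with $P\ne1$ such that $\chi\gg|I|^{-4/3}$, and such that either $\chi\gg1/|I|$ or $w\le3|P|$.
\end{lemma}

\begin{proof}
In the Riemann--Hurwitz formula for $\chi$, a tame branch point contributes $1-1/|I|$ and a wild one contributes $1+(w-1)/|I|$. So $Y$ has genus $0$, and by Hurwitz's argument there is a wild point. If there is a second wild point, or if there are two tame points (necessarily of order $2$), then there are no others, and $\chi$ is the sum of $(w-1)/|I|$ over the wild points. Then $\chi\ge1/|I|$ for one of them.

Otherwise $\chi=(w-1)/|I|-1/v$ for an integer $v\ge1$. The Swan conductor of $1_C^I$ is $w/|C|$, so $|C|$ divides $w$. Hence $a=vw/|C|-|P|$ is an integer. Since $v|P|\chi=a-v/|C|$, we have $a\ge1$, and $\chi\ge1/|I|$ if $v\le|C|/2$. Also $w\ge\max(2,|P|-1)$, so $w-1\ge|P|/3$, and $\chi\ge1/(6|C|)$ if $v\ge6|C|$.

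We may thus assume that $|C|/2<v<6|C|$ and $\chi<1/|I|$. Then $|C|\le w\le3|P|$ and $|I|\chi\ge1/v\gg1/|C|$. In particular we may assume that $|P|$ is large. Eliminating $v$ gives
\[|I|\chi=\frac{aw-|P|-a}{|P|+a},\]
which is $\gg1$ if $a\ge2$. Let $a=1$. Then $w>|P|+1$, so $I_2=\dots=I_j\ne I_{j+1}$ for some $j\ge2$. Choose an irreducible character $\rho$ of $P/I_{j+1}$ that is nontrivial on $I_2$. By (E5), applied to $P$, the number $\rho(1)(j-1)|I_2|/|P|$ is an integer. Thus $(j-1)|I_2|\ge|P|^{1/2}$, and $w\ge|P|-1+|P|^{1/2}/2$. Hence $|I|\chi\gg|P|^{-1/2}$. Finally $\min(|C|,|P|^{1/2})\le|I|^{1/3}$.
\end{proof}

\begin{lemma}\label{pcyc}
A primitive $p$-by-cyclic group of degree $a$ has order at most $a^2$, and its Sylow $p$-subgroup is trivial or regular.
\end{lemma}

\begin{proof}
If the Sylow $p$-subgroup is trivial, the group is cyclic of order $a$. Otherwise that subgroup is nilpotent and normal, so it is the regular socle. A point stabilizer is then a cyclic irreducible linear group, of order less than $a$.
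\end{proof}

\section{Reduction to one simple factor}\label{sec:red}

Let $G$ be the monodromy group of an indecomposable cover $X\to Y$ of degree $n$, with Galois closure $Z$, and let $g=g(X)$. If $\varphi$ is the fixed point ratio on the $n$ sheets, then
\[2g-2=n\,e(\varphi).\]
Suppose that $G$ has a minimal normal subgroup $N=S_1\times\dots\times S_t$, where $S_i\cong S$ is nonabelian simple. The almost simple group $A=N_G(S_1)/C_G(S_1)$ acts faithfully on $Z/C_G(S_1)$; we write $\chi_A$, $\mu_A$, $e_A$ for the corresponding quantities. For $x\in G$, let $j(x)$ be the number of factors moved by $x$. On each factor $S_i$ that it normalizes, $x$ induces an element $x_i\in A$, defined up to conjugacy. Sums and products involving $x_i$ run over these factors.

By the O'Nan--Scott theorem~\cite[Chapter~4]{DM}, there are two possibilities. In the \emph{product case}, $A$ is primitive on a set $\Delta$ and $G\le A\wr\Sym(t)$ acts on $\Delta^t$, with $t\ge1$. Here put $\delta=|\Delta|$ and let $\kappa$ be the fixed point ratio on $\Delta$. Otherwise a point stabilizer of $N$ is trivial or is a product of full diagonal subgroups, each involving at least two factors. Here put $\delta=|S|^{1/2}$ and $\kappa(y)=|y^S|^{-1/2}$ for $y\in S$. In both cases $\delta^t\le n\le\delta^{2t}$. For $\alpha\in A$, define
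\[\beta=\Big(\frac1{|S|}\sum_{y\in S}\kappa(y)\Big)^{1/4},\qquad\Phi(\alpha)=\Big(\frac1{|S|}\sum_{z\in S}\kappa([\alpha,z])\Big)^{1/2}.\]
Then $\Phi(\alpha)<1$ for $\alpha\ne1$. Since $S$ has at most $|S|^{1/2}$ conjugacy classes~\cite{FG}, we have $\beta\le\delta^{-1/8}$.

\begin{lemma}\label{fpr}
For all $x\in G$,
\begin{equation}\label{prod}
\varphi(x)\le\beta^{j(x)}\prod\Phi(x_i).
\end{equation}
In the product case, \eqref{prod} also holds with $\delta^{-1/2}$ and $\kappa$ in place of $\beta$ and $\Phi$.
\end{lemma}

\begin{proof}
The last statement is immediate from the product action. A random conjugate of $(y_1,\dots,y_b)\in S^b$ lies in a given diagonal subgroup with probability $0$ or $|y_1^S|^{1-b}$, and in the latter case all $|y_i^S|$ are equal. So in every case $\varphi(y)\le\prod\kappa(y_i)$ for $y\in N$.

Choose $z\in N$ uniformly. As $N$ is transitive, the expected proportion of points fixed by both $x$ and $x^z$ is $\varphi(x)^2$. These points are fixed by $[x,z]$. Discard one coordinate from each nontrivial cycle of $x$ on the factors. The remaining coordinates of $[x,z]$ are independent. At least $j(x)/2$ of them belong to moved factors and are uniform, and the coordinate at a normalized factor is $[x_i,z_i]$. This gives~\eqref{prod}.
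\end{proof}

\begin{lemma}\label{induce}
Let $(\beta,\Phi)$ be either pair in Lemma~$\ref{fpr}$, and put $\eps=t\beta^{t/2}$. Let $F$ be a class function on $A$ with $\Phi^{\max(1,t/2)}\le F\le1$. If $\beta,\eps\le1/2$ and $e_A(F)\ge8\eps$, then $e(\varphi)\ge e_A(F)/(4t)$.
\end{lemma}

\begin{proof}
Put $F^*(x)=\sum F(x_i)$, so that $e(F^*)=e_A(F)$ by (E3). By~\eqref{prod} and the inequality of the means, $t\varphi(x)$ is at most $F^*(x)$ if $j(x)=0$, and at most $2\beta^2F^*(x)$ if $2\le j(x)\le t/2$. It is at most $\eps$ if $j(x)>t/2$. As $F^*\le t$, it follows that $t\varphi\le\eps+(1-\eps/t)F^*$, with equality at the identity. Therefore $t\,e(\varphi)\ge-2\eps+e_A(F)/2$.
\end{proof}

\begin{lemma}\label{many}
Let $t\ge2$, and let $\theta$ be the largest of $\beta$ and the $\Phi(\alpha)$ with $\alpha\ne1$. If $\theta^{t/4}\le(2t|A|)^{-2}$, then $e(\varphi)\ge(t|A|)^{-2}$.
\end{lemma}

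\begin{proof}
Let $K=C_G(S_1S_2)$ and let $\psi$ be the fixed point ratio on $G/K$. Since $S_1S_2$ acts faithfully on $Z/K$, this curve has genus at least $2$, and so $e(\psi)\ge2(t|A|)^{-2}$. If $x$ fails to centralize exactly $j$ factors, then $\psi(x)\ge1-2j/t$ and $\varphi(x)\le\theta^j$. Put $\eps=\theta^{t/4}$. By convexity, $\theta^j\le1-2j/t$ for $j\le t/4$. Hence $\varphi\le\eps+(1-\eps)\psi$, and $e(\varphi)\ge-2\eps+(1-\eps)e(\psi)$.
\end{proof}

\section{Groups with alternating socle}

In Lemma~\ref{althur} and Proposition~\ref{core}, the group $\Alt(m)$ or $\Sym(m)$ acts faithfully on a curve, and $m\to\infty$. Let $f$ be the fixed point ratio on $\{1,\dots,m\}$. Pairs and triples are ordered and have distinct entries.

\begin{lemma}\label{althur}
We have $\chi\gg m^{-8/3}$.
\end{lemma}

\begin{proof}
Suppose that $\chi=o(m^{-8/3})$, and take $I$ as in Lemma~\ref{small}. Then $|I|/m^2\to\infty$, so~\eqref{orbits} gives
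\begin{equation}\label{pairs}
\orb(I,\text{pairs})+\orb(P,\text{pairs})/|C|\le2+o(1).
\end{equation}
An intransitive group has at least three orbits on pairs, so $I$ is transitive. By Lemma~\ref{pcyc} it is imprimitive, say with $a$ blocks of size $b$. It then has exactly two orbits on pairs. Thus $I$ is $2$-transitive on the blocks, the stabilizer of a block is $2$-transitive on that block, and $\orb(P,\text{pairs})=o(|C|)$.

By Lemma~\ref{pcyc}, $I$ has at least $\max(a,b)-3\ge\sqrt m-3$ orbits on triples. So $|I|\ll m^{5/2}$ by~\eqref{orbits}. Now $\chi|I|\to0$, and Lemma~\ref{small} gives $w\le3|P|$. If $P$ acts nontrivially on an $I$-set $\Gamma$, then (E5) gives $1\le\sw(\mathbb C\Gamma)\le|\Gamma|w/|I|$, whence $|C|\le3|\Gamma|$.

If $P$ moves a block, then it induces a regular group on the blocks. Hence $\orb(P,\text{pairs})\ge a-1$ and $|C|\le3a$, a contradiction. Otherwise a cyclic group is $2$-transitive on the blocks, so $a=2$, and $P$ induces a regular group on a block. Then $\orb(P,\text{pairs})\ge m/2-1$ and $|C|\le3m$, again a contradiction.
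\end{proof}

\begin{proposition}\label{core}
We have $m^3e(f^4)\to\infty$.
\end{proposition}

\begin{proof}
Suppose that $e(f^4)\le O(m^{-3})$ along a sequence. There are five orbits on $\{1,\dots,m\}^3$, so $-10m^{-3}\le e(f^3)\le e(f^4)$. Therefore
\begin{equation}\label{gap}
\mu(f^3(1-f))=O(m^{-3}).
\end{equation}
Put $\eta=m^{-1/4}$ and $B=\{x\ne1:f(x)\ge1-\eta\}$. Outside $B\cup\{1\}$ we have $f^4\le\eta^{-1}f^3(1-f)$. Hence
\[\chi=e(f^4)+\mu(f^4)\le\mu(B)+O(m^{-11/4}).\]
On $B$ we have $f^3(1-f)\ge1/m$. Using Lemma~\ref{althur} and~\eqref{gap}, we obtain
\begin{equation}\label{muB}
m^{-8/3}\ll\chi\ll\mu(B)\ll m^{-2}.
\end{equation}

For a ramification group $H$, put $B_H=(B\cap H)\cup\{1\}$. On $B_H^2\setminus B_H$ we have $f^3(1-f)\ge\eta/2$. If $|B_H^2|\ge\frac32|B_H|$ whenever $B_H\ne\{1\}$, then $\mu(f^3(1-f))\ge\eta\mu(B)/4\gg m^{-35/12}$, contrary to~\eqref{gap}. So there is $H=I_i$ with $B_H\ne\{1\}$ and $|B_H^2|<\frac32|B_H|$.

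By an argument of Freiman, $K=B_H^2$ is a subgroup: for $x\in K$ we have $|xB_H\cap B_H|>|B_H|/2$, so $x^{-1}B_H$ meets $yB_H$ for all $x,y\in K$. It is normal in $I$. Its support $\Sigma$ is therefore $I$-invariant. An average element of $K$ moves at least half of $\Sigma$, so $2\le|\Sigma|\le4\eta m$. Also $1/|I|\le\mu(B)$. By~\eqref{orbits} and~\eqref{muB}, $I$ has $O(1)$ orbits on pairs. Hence it has only $O(|\Sigma|)=o(m)$ orbits on the triples that meet $\Sigma$.

Let $\pi_2$, $\pi_3$ be the permutation characters on pairs and triples, and put $u=(m-2)\pi_2-\pi_3$. Then $u\ge0$ and $u(1)=0$. Since $e(\pi_3)\le m^3e(f^3)+8\le O(1)$, we have
\[\mu(u)=e(\pi_3)-(m-2)e(\pi_2)\le2m+O(1).\]
On the other hand, $\mu(u)$ is at least the mean of $u$ on $I$. Each $I$-orbit on pairs contributes to this mean the nonnegative amount $m-2-b$, where $b$ is the number of orbits on triples above it. At least three orbits consist of pairs meeting $\Sigma$, since the first entry, the second entry, or both may lie in $\Sigma$. So $\mu(u)\ge3m-o(m)$, a contradiction.
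\end{proof}

We return to the setting of Section~\ref{sec:red}, with $S=\Alt(m)$ and $m\to\infty$. Put $F=f^4+(1-f)m^{-3}$.

\begin{lemma}\label{altfpr}
Outside the product case, $\Phi\le F$. In the product case, $\kappa\le F$ provided that a point stabilizer $R$ of $A$ on $\Delta$ is transitive on $\{1,\dots,m\}$.
\end{lemma}

\begin{proof}
Let $\alpha\ne1$ move $s$ points. It suffices to obtain the bound $0.65$ when $s\le m/10$, and the bound $m^{-4}$ when $s>m/10$.

Fix $h$. If $s\ge3h$, choose $y_1,\dots,y_h$ such that the $2h$ points $y_i$, $y_i\alpha$ are distinct. Conjugating by products of disjoint transpositions $(y_i\alpha\ \,z_i)$ gives $\gg m^h$ distinct conjugates of $\alpha$, each differing from $\alpha$ at no more than $4h$ points. In particular $|\alpha^S|$ exceeds every fixed power of $m$ if $s>m/10$, and only $m^{O(1)}$ elements $y$ satisfy $|y^S|\le m^{20}$. Outside the product case, it follows that $\Phi(\alpha)^2\le2m^{-10}$ if $s>m/10$. Always $\Phi(\alpha)^2\le m^{-1}+m^{-1/2}$.

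If $R$ is primitive, then by Jordan's theorem its minimal degree exceeds $40$ for large $m$. Take $h=5$. The sets of conjugates obtained above from distinct conjugates of $\alpha$ in $R$ are disjoint. Thus $\kappa(\alpha)\ll m^{-5}$.

Finally let $\Delta$ be the set of partitions into $a$ blocks of size $b$, and choose one at random. Suppose that $s\le m/10$, and let $y$ be a moved point. If the partition is invariant, then either $y$ and $y\alpha$ share a block, or the block of $y$ contains no fixed point. This has probability at most $1/2+1/10$.

Now suppose that $s>m/10$, so that $\alpha$ has at most $19m/20$ cycles. Number the blocks. There are at least $a^m(m+1)^{-a}$ numbered partitions, and $\alpha$ permutes the blocks of at most $a!\,a^{19m/20}$ of them. This suffices if $a\le\sqrt m$. If $b<\sqrt m$, take $h=25$ above. With probability $1-O((b/m)^{10})=1-O(m^{-5})$, the $50$ points lie in more than $40$ blocks. Then for some five indices $i$, the ten points $y_i$, $y_i\alpha$ lie in different blocks. Given the blocks of these five points $y_i$, invariance prescribes five further blocks, an event of probability $O(m^{-5})$.
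\end{proof}

\begin{proposition}\label{alt}
If $G$ is not as in Theorem~$\ref{main}(1)$, then $g\to\infty$.
\end{proposition}

\begin{proof}
We have $e_A(F)\ge e_A(f^4)-m^{-3}(e_A(f^4)+2)$, so $m^3e_A(F)\to\infty$. In the cases of Lemma~\ref{altfpr}, $\delta$ exceeds every fixed power of $m$, and Lemma~\ref{induce} gives $2g-2\ge\delta^t/(tm^3)$.

So let $\Delta$ be the set of $k$-subsets, where $k<m/2$ and $K=kt\ge4$. For $k'\le k$, the permutation module on $k'$-subsets embeds in $\mathbb C\Delta$, and the same holds for the $t$th tensor powers. By (E2), decreasing $k$ does not increase $g$. We may therefore assume that $(k,t)$ is $(4,1)$, $(2,2)$, $(2,3)$, or $(1,t)$ with $t\ge4$. If $t\ge13$, apply Lemma~\ref{induce} to the pair $(m^{-1/2},f)$ and the function $f^4$, obtaining $2g-2\ge m^{t-3}/t$.

It remains to treat $4\le K\le12$. Regard the members of $\Delta^t$ as $K$-subsets of a set of $tm$ points. Let $\Omega^*$ be the set of all their orderings, and let $\varphi^*$ be the fixed point ratio on $\Omega^*$. For $j=0,1,2$, let $\varphi_j(x)$ be the proportion of members of $\Omega^*$ whose first $j$ entries form an $x$-invariant set. This is a convex combination of fixed point ratios on $G$-orbits of size $\gg m^j$, so $e(\varphi_j)\ge-O(m^{-j})$. We claim that
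\begin{equation}\label{unordered}
\varphi-\varphi^*\ll\sum_{j=0}^2m^{j-3}(\varphi_j-\varphi^*).
\end{equation}

Let $T\in\Delta^t$ be fixed by $x$ setwise but not pointwise, and let $y$ lie in a longest cycle of $x$ on $T$. If this cycle has length $2$, let $J$ be an invariant $2$-subset of $T$ disjoint from it. If it has length $3$ and $x$ fixes a point of $T$, let $J$ consist of such a point. Otherwise let $J=\emptyset$. In each case $T$ is determined by $J$, $y$ and at most $K-4$ further points. If $|J|=j$, then $\gg m^{K-j-1}$ members of $\Omega^*$ begin with $J$ followed by $y$, and they are counted by $\varphi_j(x)$ but not by $\varphi^*(x)$. Hence there are $\ll m^{j+1}(\varphi_j-\varphi^*)(x)$ possible pairs $(J,y)$. This proves~\eqref{unordered}.

Apply $\mu$ to~\eqref{unordered}, using $\mu(\varphi_j-\varphi^*)=e(\varphi^*)-e(\varphi_j)$. We get
\[e(\varphi)\ge(1-O(1/m))\,e(\varphi^*)-O(m^{-3}).\]
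The inequality of the means gives $t\varphi^*(x)\le\sum f(x_i)^4$, so $e(\varphi^*)\ge e_A(f^4)/t$. By Proposition~\ref{core}, $2g-2\gg m^{K-3}$.
\end{proof}

\section{Modules in characteristic different from $p$}

Let $G$ act faithfully on $Z$, let $\ell\ne p$ be prime, and let $M$ be a self-dual $\Fb_\ell G$-module. It defines a locally constant sheaf on the unramified part of $Y$. For the direct image of this sheaf on $Y$, both $H^0$ and $H^2$ have dimension $\dim M^G$. The Grothendieck--Ogg--Shafarevich formula~\cite[V.2.12]{Mi} therefore gives
\[(2g(Y)-2)\dim M+\sum_{I}\sum_{i\ge0}\frac{|I_i|}{|I|}\dim(M/M^{I_i})\ge-2\dim M^G.\]
Combining this with the Riemann--Hurwitz formula, we obtain
\begin{equation}\label{gos}
\sum_{I}\sum_{i\ge0}\frac{|I_i|\dim M^{I_i}-\dim M}{|I|}\le\chi\dim M+2\dim M^G.
\end{equation}
A $p$-by-cyclic group $H$ has a normal $\ell$-complement $H_0$ with cyclic quotient. Counting Jordan blocks shows that
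\begin{equation}\label{jordan}
|H|\dim M^H\ge|H_1|\dim M^{H_1}\qquad\text{for }H_0\le H_1\le H.
\end{equation}
Taking $H_1=H_0$, we see that every term on the left of~\eqref{gos} is nonnegative if the Brauer character of $M$ is nonnegative.

\begin{lemma}\label{scott}
Let $U$ be an $\Fb_\ell G$-module of dimension $D$, let $\eta\le1/24$, and let $B\subseteq G\setminus\{1\}$ be a normal subset such that $\rk(x-1)\le\eta D$ on $U$ for all $x\in B$. Then
\[(1-24\eta)\mu(B)\le\chi+2D^{-2}\dim\End_G(U).\]
\end{lemma}

\begin{proof}
By~\eqref{gos} with $M=\End(U)$, it suffices to show that
\begin{equation}\label{local}
|H|\dim\End_H(U)\ge(1+(1-24\eta)b)D^2
\end{equation}
for each $p$-by-cyclic subgroup $H$ with $b=|B\cap H|\ge1$. By~\eqref{jordan}, we may assume that $H$ is generated by $H_0$ and $B\cap H$. Then $H=H_0\langle x\rangle$, where $x$ is the $\ell$-part of an element of $B$, and $\rk(x-1)\le\eta D$.

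Consider the homogeneous components of $U$ under $H_0$. The sum of those moved by $x$ has dimension at most twice the rank of $x-1$ on it. As $H/H_0$ is cyclic, a component preserved by $x$ has the form $\rho\otimes U_\rho$, where $\rho$ is an $H$-module irreducible under $H_0$, and $H_0$ acts trivially on $U_\rho$. Since $x$ is unipotent on $\rho$, its fixed space on this component has dimension at most $\dim\rho\cdot\dim U_\rho^x$. Hence $U'=\bigoplus\rho\otimes U_\rho^x$ has codimension at most $2\eta D$. If $\psi$ is the Brauer character of $U'$, then
\[\dim\End_H(U)\ge\sum_\rho\dim\End_{\langle x\rangle}(U_\rho)\ge\sum_\rho(\dim U_\rho^x)^2=\frac1{|H_0|}\sum_{y\in H_0}|\psi(y)|^2.\]
Some coset of $H_0$ contains at least $(1+b)/|H:H_0|$ elements of $B\cup\{1\}$. Dividing by one of them, we find that many $y\in H_0$ with $\rk(y-1)\le2\eta D$. For these, $|\psi(y)|\ge(1-6\eta)D$. So the left side of~\eqref{local} is at least $(1-12\eta)(1+b)D^2$, which suffices.
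\end{proof}

For bounds of the following kind in bounded dimension, compare~\cite{Gu}.

\begin{lemma}\label{bounded}
If $G\le\GL_D(\Fb_\ell)$ and $\chi>0$, then $\chi$ is at least a positive constant depending only on $D$.
\end{lemma}

\begin{proof}
Each $P$ is monomial, so has an abelian subgroup of index at most $D!$. By the Chermak--Delgado theorem it has a characteristic abelian subgroup $P_0$ of index at most $(D!)^2$. As $C$ permutes the weights of $P_0$, a subgroup of index at most $D!$ in $C$ centralizes $P_0$. So the irreducible complex characters of $I$ have degree at most $J=(D!)^3$.

If $I_j\ne I_{j+1}$, apply (E5) to an irreducible character of $I/I_{j+1}$ that is nontrivial on $I_j$. It follows that $J!\sum_{i\le j}|I_i|/|I|$ is an integer. Thus in
\[\chi=2g(Y)-2+\sum_I\sum_{i\ge0}\frac{|I_i|}{|I|}\Big(1-\frac1{|I_i|}\Big),\]
each distinct nontrivial ramification group has total coefficient in $\frac1{J!}\mathbb Z$. If $\chi\le1$, these coefficients sum to at most $6$. Then $J!\chi$ is a bounded integer minus a sum of at most $6J!$ unit fractions. Such sums contain no infinite strictly increasing sequence, and the lemma follows.
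\end{proof}

The next lemma is well known.

\begin{lemma}\label{nilp}
Let $R$ be a finite nilpotent linear group of dimension $u$ whose characteristic abelian subgroups are scalar. Then $|R:Z(R)|\le u^2$.
\end{lemma}

\begin{proof}
Let $R_1\le R_2$ be the first two terms of the upper central series. Then $Z(R_2)=R_1$, so $C_R(R_2)/R_1$ meets the centre of $R/R_1$ trivially, and is trivial. Thus commutation embeds $R/R_1$ in $\Hom(R_2/R_1,R_1)$. Representatives of the cosets of $R_1$ are therefore eigenvectors for conjugation by $R_2$ with distinct characters, and so are linearly independent.
\end{proof}

\begin{lemma}\label{length}
Let $H\le\GL(W)=\GL_d(\Fb_\ell)$ be finite, with $p$-by-cyclic image in $\PGL(W)$. Then $\dim\End_H(W^{\otimes3})\to\infty$ as $d\to\infty$, uniformly in $p$ and $\ell$.
\end{lemma}

\begin{proof}
The group $H$ is generated by its normal Sylow $p$-subgroup $P$, scalars, and one $p'$-element. If the scalars of $H$ act as scalars on a module $U$, then $\dim\End_H(U)$ is at least the composition length of $U$. Indeed, by Clifford theory we may assume that $U$ is homogeneous under $P$, of multiplicity $b$. Then $H$ acts on the matrix algebra $\End_P(U)$ through a single automorphism, whose fixed space has dimension at least $b$.

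It is thus enough to bound $d$ when $W^{\otimes3}$ has length at most $K$. Passing to a largest composition factor, we may assume that $W$ is irreducible. It is induced from a primitive module $W_1$ of a subgroup $H_1$. By Mackey's formula, $H$ has at most $K$ orbits on $(H/H_1)^3$, and $W_1^{\otimes3}$ has length at most $K$ under $H_1$. A maximal chain of subgroups from $H_1$ to $H$ has at most $K$ steps. Each step gives a primitive $p$-by-cyclic group of some degree $a$ with at most $K$ orbits on the $a^3$ sequences of three points. So $a\le K$ by Lemma~\ref{pcyc}, and $|H:H_1|\le K^K$.

Replace $H_1$ by its image on $W_1$, let $R$ be its Sylow $p$-subgroup, and put $u=\dim W_1$. Abelian normal subgroups of $H_1$ are scalar, so $|R:Z(R)|\le u^2$. The $p'$-generator has order at most $u^2$ on the Frattini quotient of $R/Z(R)$. By coprime action the corresponding power centralizes $R$, and hence is scalar. So the scalars have index at most $u^4$ in $H_1$, and the composition factors of $W_1^{\otimes3}$ have dimension at most $u^2$. Therefore $u\le K$.
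\end{proof}

\section{Groups with socle of Lie type}

Let $S$ be a simple group of Lie type of rank $r$ over $\F_q$, and put $\Lambda=\log|S|$. Then $\Lambda$ has the order of magnitude of $r^2\log q$, and $|\Out(S)|\ll\Lambda$. The group $S$ has $q^{O(r)}$ conjugacy classes~\cite{FG}. Its nontrivial irreducible projective representations in characteristic not dividing $q$ have degree at least $q^{cr}$~\cite{LS}, so its proper subgroups have index at least $q^{cr}$. Larsen and Tiep~\cite[Theorem~A]{LT} proved that, for every irreducible character $\psi$ and every $y\in S$,
\begin{equation}\label{LT}
|\psi(y)|\le\psi(1)^{1-c\log|y^S|/\Lambda}.
\end{equation}

If $r$ is large, then $S$ is classical. Let $\tilde S$ be the corresponding group $\SL(W)$, $\mathrm{SU}(W)$, $\mathrm{Sp}(W)$ or $\Omega(W)$, where $W$ has dimension $d$ over $\F_Q$, $Q\in\{q,q^2\}$, and any form is nondegenerate. Each $\alpha\in\Aut(S)$ is induced by a semilinear bijection $\xi$ from $W$ to $W$ or, in the linear case, to $W^*$~\cite[\S2.1]{KL}. If $\xi\in\GL(W)$, let $\nu(\alpha)$ be the least rank of $\xi-\lambda$ with $\lambda\in\Fb_Q$. Otherwise put $\nu(\alpha)=d$. When $\nu(\alpha)<d/2$, the scalar $\lambda$ is unique and so lies in $\F_Q$. It follows that at most $Q^{2sd}$ elements of $S$ have $\nu\le s$.

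The group $\tilde S$ contains $\Alt(b)$, with $b\ge d/2-1$, permuting a basis of $W$ with two natural orbits and at most two fixed points. Counting its orbits on tuples gives the following.
\begin{itemize}
\item[$(*)$] A tensor product of boundedly many Galois twists of $W$ and $W^*$ has a space of $\tilde S$-invariants of bounded dimension.
\end{itemize}

\begin{lemma}\label{classes}
Let $S$ be classical, with $d$ large. A linearly independent $b$-tuple of vectors, where $b\le d/10$, has an $\tilde S$-orbit of size at least $Q^{b(d-b-1)-2}$. Also $|\alpha^S|\ge Q^{cd\nu(\alpha)}$ for all $\alpha\in\Aut(S)$.
\end{lemma}

\begin{proof}
The index of $\tilde S$ in the full isometry group is at most $Q^2$. By Witt's lemma, we need only count independent tuples with prescribed values of the forms. Having chosen fewer than $b$ vectors, take a hyperbolic pair $v,v'$ orthogonal to them, and seek the next vector as $v_0+av+v'$ with $v_0\perp v,v'$. At least $Q^{d-b-1}$ vectors $v_0$ give the correct inner products, and $a$ can be chosen to give the correct norm. In the linear case the count is immediate. There the same bound holds for $b/2$ independent vectors together with $b/2$ independent linear forms, because $\GL(W)$ is transitive on such systems with given pairings.

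If $\nu(\alpha)\le4$, the second assertion follows from the bound on indices of subgroups. So let $1\le h\le d/20$ and $\nu(\alpha)>4h$. We claim that some $\tau=(v_1,v_1\xi,\dots,v_h,v_h\xi)$ is a system of the kind just counted. This is clear if $\xi$ maps to $W^*$. Otherwise, suppose that a maximal independent tuple of this shape spans a space $T$ of dimension less than $2h$, and let $T'$ be a complement. Every nonzero vector of $T'$ is an eigenvector for $\xi$ followed by projection to $T'$. So this map is a scalar $\lambda$, nonzero as $\dim T'>\dim T$. Then $\xi$ is linear and $\xi-\lambda$ maps $T'$ into $T$. This gives $\nu(\alpha)<4h$, and the claim follows.

The subgroup of $\tilde S$ commuting with $\xi$ has index at most $Q$ in the preimage of $C_S(\alpha)$, and its orbit on $\tau$ has size at most $Q^{hd}$. Hence $|\alpha^S|\ge Q^{hd-4h^2-2h-3}\ge Q^{hd/2}$. Now take $h$ maximal.
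\end{proof}

\begin{lemma}\label{liefpr}
In the setting of Section~$\ref{sec:red}$, if $|S|$ is large, then $\Phi(\alpha)\le q^{-c}$ for $\alpha\ne1$. If $S$ is classical with $d$ large, then $\Phi(\alpha)\le\delta^{-c\nu(\alpha)/d}$.
\end{lemma}

\begin{proof}
We first show that, for $y\in S$,
\begin{equation}\label{kappa}
\kappa(y)\le\delta^{-c}+\delta^{-c\log|y^S|/\Lambda}.
\end{equation}
Only the product case needs proof. If $S$ has at most $\delta^{1/4}$ classes, then the constituents of $\mathbb C\Delta$ of degree at most $\delta^{1/4}$ have total dimension at most $\delta^{3/4}$. Otherwise $\delta\le q^{O(r)}$, and only the trivial constituent has degree less than $\delta^c$. Applying~\eqref{LT} to the remaining constituents gives~\eqref{kappa}.

For random $z\in S$, the commutator $[\alpha,z]$ is uniform on a set of size $|\alpha^S|$. So $\Phi(\alpha)^2\le2q^{-cr}+q^{-c}$ for $\alpha\ne1$, which gives the first assertion. In the classical case, Lemma~\ref{classes} and the count of elements with $\nu\le s$ show that $\nu([\alpha,z])\ge c\nu(\alpha)$, except with probability $Q^{-cd\nu(\alpha)}$. As $\delta\le|S|\le Q^{d^2}$, it follows from~\eqref{kappa} and Lemma~\ref{classes} that $\Phi(\alpha)^2\le3\delta^{-c\nu(\alpha)/d}$. A weighted geometric mean with the first bound removes the factor $3$.
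\end{proof}

\begin{lemma}\label{liehur}
Let $S$ act faithfully on a curve, with $\chi>0$. If $q$ is not a power of $p$, then $\chi\gg\Lambda^{-4}$. If $q$ is a power of $p$ and $S$ is classical with $d$ large, then $\chi\gg Q^{-8d/3}$.
\end{lemma}

\begin{proof}
We may assume that $\chi<1/42$, and take $I$ as in Lemma~\ref{small}. Suppose that $q$ is a power of $\ell\ne p$. If $r$ is bounded, use Lemma~\ref{bounded}. Otherwise let $M=\End(W^{\otimes3})\otimes\Fb_\ell$. This $S$-module has nonnegative Brauer character, so~\eqref{gos} gives
\[\dim M^I\le d^6(\chi+1/|I|)+2\dim M^S.\]
By Lemma~\ref{length} and $(*)$, we have $\chi+1/|I|\ge d^{-6}$ for large $d$. Lemma~\ref{small} now gives $\chi\gg d^{-8}\gg\Lambda^{-4}$.

Suppose that $q$ is a power of $p$. Let $\Pi$ be the set of singular points of $W$ (all points in the linear case). The fixed points of $P$ form a nonempty proper $I$-invariant subset $\Pi_0$. Assume that $I$ has at most two orbits on each $S$-orbit in $\Pi\times\Pi$. Then it has exactly two orbits on $\Pi$, and the stabilizers $I_v$ and $S_v$ have the same orbits on $\Pi$ for every $v\in\Pi$. So $\Pi_0$ is invariant under all $S_v$, and hence under $S$, which is absurd. Therefore~\eqref{orbits} gives $\chi+2/|I|\ge Q^{-2d}$, and Lemma~\ref{small} completes the proof.
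\end{proof}

In the next two propositions we use the setting of Section~\ref{sec:red}.

\begin{proposition}\label{cross}
If $q$ is not a power of $p$ and $|S|\to\infty$, then $g\to\infty$.
\end{proposition}

\begin{proof}
By Lemma~\ref{liehur} and (E4), $\chi_A\gg\Lambda^{-5}$. If $S$ is classical with $d\ge\Lambda^{1/3}$, put $B=\{\alpha\in A:1\le\nu(\alpha)\le\sqrt d\}$. Otherwise $\log q\gg\Lambda^{1/3}$, and we put $B=\emptyset$. By Lemma~\ref{liefpr}, $\Phi\le2^{-c}$ on $B$, and $\Phi\le2^{-c\Lambda^{1/6}}$ outside $B\cup\{1\}$.

Suppose that $B\ne\emptyset$. Let $U$ be the $A$-module induced from the module $\End(W)^{\otimes4}\otimes\Fb_Q$ of the normal subgroup $A\cap\PGL(W)$. For $\alpha\in B$, the rank of $\alpha-1$ on $U$ is at most $8d^{-1/2}\dim U$. By $(*)$,
\[\dim\End_A(U)/(\dim U)^2\ll d^{-16}=o(\chi_A).\]
Lemma~\ref{scott} gives $\mu_A(B)\le(1+o(1))\chi_A$. So in all cases
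\[e_A(\Phi)\ge\chi_A-2^{-c}\mu_A(B)-2^{-c\Lambda^{1/6}}(\chi_A+2)\gg\Lambda^{-5}.\]
Since $\log\delta\gg\sqrt\Lambda$, Lemma~\ref{induce} applies with $F=\Phi$, and $2g-2\gg\delta^t/(t\Lambda^5)$.
\end{proof}

\begin{proposition}\label{defining}
There is an absolute constant $\gamma$ such that, if $q$ is a power of $p$ and $n>q^{\gamma r}$, then $2g-2\ge\sqrt n$.
\end{proposition}

\begin{proof}
Otherwise take a sequence of counterexamples with $\log n/(r\log q)\to\infty$. Suppose first that $r$ is bounded. Then $t\to\infty$. By Lemma~\ref{liefpr}, the number $\theta$ of Lemma~\ref{many} is at most a fixed negative power of $|A|$; this is also clear for bounded $|S|$. That lemma gives $2g-2\ge n(t|A|)^{-2}\ge\sqrt n$.

So we may assume that $S$ is classical and $d\to\infty$. By Lemma~\ref{liehur} and (E4), $\chi_A\ge Q^{-3d}$. Let $\psi$ be the fixed point ratio of $A$ on independent $10$-tuples of points of $W$, together with those of $W^*$ in the linear case. All orbits have size at least $Q^{9d}$ by Lemma~\ref{classes}, so $\mu_A(\psi)\le\chi_A+2Q^{-9d}$. If $\nu(\alpha)<d/2$, counting tuples in an eigenspace gives $\psi(\alpha)\ge Q^{-10\nu(\alpha)}/2$.

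Put $F=\Phi^{t/2}$. By Lemma~\ref{liefpr}, $F(\alpha)\le n^{-c\nu(\alpha)/d}\le Q^{-20\nu(\alpha)}$. Hence $F\le\psi/2+Q^{-9d}$ away from the identity, and $e_A(F)\ge\chi_A/3$. Also $t\beta^{t/2}\le n^{-1/64}\le Q^{-9d}$. Lemma~\ref{induce} gives $2g-2\ge nQ^{-3d}/(12t)\ge\sqrt n$, a contradiction.
\end{proof}

\section{Affine groups: proof of Theorem~\ref{affine}}

Let $G=V\rtimes G_0$, where $V=\F_\ell^d$, $\ell\ne p$, and $G_0$ is irreducible. We assume that $\chi>0$ and that $n=\ell^d\to\infty$. In this section $\Lambda=\log n$.

\begin{lemma}\label{affhur}
We have $\chi\ge2^{-(\log\Lambda)^{O(1)}}$.
\end{lemma}

\begin{proof}
Write $V=V_1\oplus\dots\oplus V_t$, where $G_0$ permutes the summands transitively and the stabilizer of $V_1$ induces on it a primitive irreducible group $H$. Suppose that $H$ has a component whose simple quotient $S$ is sufficiently large and is alternating or of Lie type in characteristic $\ell$. As $\log|H|\le\Lambda^2$, some subgroup of index $\Lambda^{O(1)}$ in $G$ maps onto $S$. Then $\chi\ge\Lambda^{-O(1)}$ by (E4) and Lemmas~\ref{althur} and~\ref{liehur}.

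Now suppose that there is no such component. Normal subgroups of $H$ act homogeneously on $V_1$. So $H$ has at most $\log d$ components, and by~\cite{LS} each simple quotient $S$ has $\log|S|\ll(\log d)^2$. Let $T$ be a maximal abelian normal subgroup of $H$. It spans a field, and $H_1=C_H(T)$ is linear over this field and has index at most $d$ in $H$. Lemma~\ref{nilp} gives $|F(H_1):T|\le d^2$. Hence $F^*(H_1)/T$ has order $R\le2^{O((\log d)^3)}$. The group $H_1/T$ acts faithfully on $F^*(H_1)$ and centralizes the cyclic group $T$, so its order is at most $R^{1+\log R}$. Thus $|H:T|\le2^{(\log\Lambda)^{O(1)}}$.

Put $u=\min(t,4)$. Let $L$ consist of the elements of $G$ whose linear parts preserve $V_1,\dots,V_u$ and act on each of them through the corresponding conjugate of $T$. Then $|G:L|\le(t|H:T|)^4$. The group $\bar L$ induced by $L$ on the affine space $V/\bigoplus_{i>u}V_i$ embeds in $(V_1\rtimes T)^u$. Since $V_1\rtimes T$ embeds in the affine group of the line over $\Fb_\ell$, we have $\bar L\le\GL_8(\Fb_\ell)$. The curve on which $\bar L$ acts has genus at least $2$: either it is $Z$, or $\bar L$ contains an elementary abelian group of order $\ell^4$. Now apply Lemma~\ref{bounded} and (E4).
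\end{proof}

\begin{lemma}\label{abelian}
The group $G_0$ has an abelian $\ell'$-subgroup $T$ with $\log|T|\gg(\log|G_0|)^{1/8}$.
\end{lemma}

\begin{proof}
If a normal subgroup $K$ of a finite group $H$ contains its centralizer, then $\log|H|\le\log|K|+(\log|K|)^2$. In particular $\log|F^*(G_0)|\gg(\log|G_0|)^{1/2}$. Each nonabelian simple group $S$ has a nilpotent $\ell'$-subgroup of order at least $2^{c\sqrt{\log|S|}}$. For large $S$, take an elementary abelian $2$- or $3$-subgroup of an alternating group, a torus in characteristic $\ell$, or a maximal unipotent subgroup in another characteristic. Since $O_\ell(G_0)=1$, the preimages of these subgroups in the components generate, with $F(G_0)$, a nilpotent $\ell'$-group $R$ satisfying $\log|R|\gg(\log|G_0|)^{1/4}$. Let $T$ be a maximal abelian normal subgroup of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{affine}$]
Put $s=\Lambda^{1/100}$ and $B=\{x\ne1:\varphi(x)\ge2^{-s}\}$. For $x\in B$ we have $\varphi(x)=1/|[V,x]|\le1/2$. We claim that $\mu(B)\le(1+o(1))\chi$.

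We may assume that there is some $x\in B$, so that $\ell\le2^s$. The conjugates of $[V,x]$ span $V$. Adjoining conjugates of the linear part of $x$ one at a time, we obtain a chain of subgroups of $G_0$ of length at least $\Lambda/s$. So the group $T$ of Lemma~\ref{abelian} has $\log|T|\gg(\Lambda/s)^{1/8}$.

Let $\lambda_1,\dots,\lambda_d$ be the weights of $T$ on $\bar V=V\otimes\Fb_\ell$. They generate the character group of $T$ and are permuted by $\lambda\mapsto\lambda^\ell$. Hence every character has the form $\prod\lambda_i^{a_i}$ with $0\le a_i<\ell$. Choose a maximal family of weights whose subfamilies have distinct products, and let $b$ be its size. Every weight is a product of members of this family with exponents in $\{0,\pm1\}$. So $|T|\le(2d\ell)^b$, and $b\ge\Lambda^{1/10}$ for large $n$.

Put $a=\lceil\Lambda^{1/20}\rceil$ and $\rho=1/(a+1)$. Let $U$ be the direct sum, over $0\le i\le d$, of $a^{d-i}$ copies of the exterior power $\bigwedge^i\bar V$. A random weight of $U$, counted with multiplicity, is a product in which each $\lambda_i$ occurs independently with probability $\rho$. Each weight therefore has multiplicity at most $(1-\rho)^b\dim U$. By Lemma~\ref{affhur},
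\[\dim\End_G(U)/(\dim U)^2\le(1-\rho)^b=o(\chi).\]
For $x\in B$, the exterior powers of $C_{\bar V}(x)$ give a fixed subspace of $U$ of dimension at least $(1-\rho)^s\dim U$. The claim follows from Lemma~\ref{scott} with $\eta=\rho s=o(1)$.

Consequently $e(\varphi)\ge\chi-\mu(B)/2-2^{-s}(\chi+2)\ge\chi/3$, and $2g-2\ge n\chi/3\ge n^{1-o(1)}$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{example}}

\begin{proof}[Proof of Theorem~$\ref{main}$]
Take $\gamma$ from Proposition~\ref{defining}. Suppose that there is a sequence of covers of fixed genus $g$, with $n\to\infty$, satisfying none of (1)--(4). We may pass to a subsequence lying in one of the following cases.

\smallskip\noindent\textsc{Case $G$ affine.} As (3) fails, $n$ is a power of a prime $\ell\ne p$. By Theorem~\ref{affine}, the Galois closure has genus at most $1$ for large $n$. In genus $0$, the socle is cyclic and $G$ is cyclic or dihedral. In genus $1$, the translations of the curve form a nontrivial abelian normal subgroup of $G$, which must be the socle. It has rank at most $2$ and index dividing $24$. So (2) holds, a contradiction.

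\smallskip\noindent\textsc{Case $S$ fixed.} In the notation of Section~\ref{sec:red}, we have $t\to\infty$, and $\theta$ is bounded away from $1$. Lemma~\ref{many} gives $2g-2\ge\delta^t(t|A|)^{-2}\to\infty$.

\smallskip\noindent\textsc{Case $|S|\to\infty$.} By the classification of finite simple groups, we may assume that $S$ is always alternating, always of Lie type in characteristic different from $p$, or always of Lie type in characteristic $p$. Propositions~\ref{alt}, \ref{cross} and~\ref{defining} respectively give $g\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{example}$]
The polynomial $y^2(y+1)^{q-2}$ has derivative $2y(y+1)^{q-3}$. So it defines a separable cover of $\mathbb P^1$ of degree $q$, branched only at $0$ and $\infty$. Let $G$ be its monodromy group. The inertia group at $0$ is generated by an element $x$ of cycle type $(2,q-2)$, and the inertia group $I=P\rtimes C$ at $\infty$ is transitive. The curve attached to a transitive $G$-set $\Gamma$ has genus $g_\Gamma$, where
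\begin{equation}\label{two}
2g_\Gamma-2=\sw(\mathbb C\Gamma)-\orb(I,\Gamma)-\orb(\langle x\rangle,\Gamma).
\end{equation}
For the natural action this gives $\sw=1$. As $q$ is a power of $p$, the group $P$ is transitive, so each nontrivial irreducible constituent of the natural $I$-module has positive Swan conductor. By (E5) there is only one, and $I$ is $2$-transitive. By Lemma~\ref{pcyc}, $P$ is regular and $I$ is sharply $2$-transitive. Then $\sw=1$ forces $I_2=1$. Since $x^{q-2}$ is a transposition, $G=\Sym(q)$.

Now let $\Gamma$ be the set of ordered triples of distinct points. Then $\sw(\mathbb C\Gamma)=(q-1)(q-2)$ and $\orb(I,\Gamma)=q-2$. Sorting triples by the number of entries in the $2$-cycle of $x$, we find
\[\orb(\langle x\rangle,\Gamma)=(q-3)(q-4)+3(q-3)+3=q^2-4q+6.\]
So $g_\Gamma=0$ by~\eqref{two}. The curve attached to the $3$-subsets is a quotient of this curve, and therefore also has genus $0$. Its map to $\mathbb P^1$ is the required rational function.
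\end{proof}

\end{document}
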